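\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{technique}[theorem]{Technique}

\newcommand{\cut}{\mathrm{cut}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\tOh}{\widetilde{O}}

\title{Zero-error and deterministic cut query algorithms\\ with core contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many cut queries are needed to find the edge connectivity of an $n$-vertex simple graph if the answer must always be correct? We prove that {\bf (i)} a zero-error randomized algorithm needs only $O(n)$ queries in expectation, which is optimal, and {\bf (ii)} a deterministic algorithm needs only $O(n\log^2 n)$ queries, which is optimal up to the factor $\log^2 n$. Both algorithms find all minimum cuts.

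Item~(i) removes the error from the $O(n)$ query algorithm of Apers, Efron, Gawrychowski, Lee, Mukhopadhyay, and Nanongkai [FOCS'22], and answers a question of theirs. In both models the best previous bound was $\tOh(n^{3/2})$, due to Kenneth-Mordoch [2026].

The two results come from one technique, \emph{core contraction}. It learns a few edges and computes the partition of the vertices that minimizes a simple objective. Either this partition proves that many vertices can be merged without destroying a non-trivial minimum cut, or the minimum value of the objective has gone up, and the increase pays for the edges learned.
\end{abstract}

\section{Introduction and contribution}\label{sec:intro}

The cut function of an undirected graph $G=(V,E)$ maps a set $S\subseteq V$ to the number of edges that leave $S$. It is the basic example of a symmetric submodular function, and its minimum $\lambda(G)$ over $\emptyset\ne S\subsetneq V$ is the \emph{edge connectivity} of $G$. Algorithms for submodular function minimization see their input through an evaluation oracle, and for the cut function a call to this oracle is known as a \emph{cut query}. Edge connectivity has therefore served as a test case for the query complexity of submodular minimization, and as a candidate for lower bounds. Only queries are counted in this model. Computation between queries is free.

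When errors are allowed the problem is well understood. Rubinstein, Schramm, and Weinberg \cite{RSW18} gave an algorithm with $\tOh(n)$ queries for $n$-vertex simple graphs, and Mukhopadhyay and Nanongkai \cite{MN20} extended this bound to weighted graphs. The main theorem of Apers, Efron, Gawrychowski, Lee, Mukhopadhyay, and Nanongkai \cite{AEG22} is that $O(n)$ queries suffice to compute the edge connectivity of a simple graph with probability at least $2/3$. Their algorithm contracts random edges, and it has no way to tell whether a contraction has destroyed the minimum cut. They asked whether $O(n)$ queries also suffice with zero error.

At that time the best bound without error was $O(n^2/\log n)$, obtained by learning the whole graph \cite{GK00}. Progress since then has come from deterministic algorithms. Anand, Saranurak, and Wang \cite{ASW25} achieved $\tOh(n^{5/3})$ queries, and Kenneth-Mordoch \cite{Ken26} recently reached $\tOh(n^{3/2})$. Both use maximum flow computations. Lee \cite{Lee26} obtained $\tOh(n^{3/2})$ for weighted graphs too. He also showed that the minimum cut value of a weighted graph can be certified by $O(n\log^2 n)$ queries, but these queries are chosen with knowledge of the graph. To our knowledge, no zero-error algorithm improving on the deterministic ones was known.

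We answer the question of Apers et al.

\begin{theorem}\label{thm:zero}
There is a zero-error randomized algorithm that makes $O(n)$ cut queries in expectation and outputs the edge connectivity and all minimum cuts of an $n$-vertex simple graph.
\end{theorem}

Stopping this algorithm after three times its expected number of queries recovers the main theorem of \cite{AEG22}. Theorem~\ref{thm:zero} is also tight. A zero-error lower bound of $\Omega(n)$ is recorded in \cite[Table~1]{AEG22}, and Zhang \cite[Corollary~4.2]{Zha26} has proved it even for deciding whether a graph is connected. The zero-error cut query complexity of edge connectivity is thus $\Theta(n)$.

Our second result removes randomness altogether, at the price of two logarithmic factors.

\begin{theorem}\label{thm:det}
There is a deterministic algorithm that makes $O(n\log^2 n)$ cut queries and outputs the edge connectivity and all minimum cuts of an $n$-vertex simple graph.
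\end{theorem}

The deterministic complexity of edge connectivity is the main open question of \cite{Ken26}. Together with the $\Omega(n)$ lower bound that follows from \cite{HMT88}, Theorem~\ref{thm:det} determines it up to a factor of $O(\log^2 n)$. In particular, cut functions of simple graphs cannot give a deterministic lower bound of $n^{1+\Omega(1)}$ for symmetric submodular minimization. Table~\ref{table:bounds} summarizes the bounds.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
& Lower & Previous upper & This paper\\
\hline
Deterministic & $\Omega(n)$ \cite{HMT88} & $\tOh(n^{3/2})$ \cite{Ken26} & $O(n\log^2 n)$ (Theorem~\ref{thm:det})\\
\hline
Zero-error & $\Omega(n)$ \cite{Zha26} & $\tOh(n^{3/2})$ \cite{Ken26} & $O(n)$ (Theorem~\ref{thm:zero})\\
\hline
\end{tabular}
\caption{Cut queries needed to compute the edge connectivity of a simple graph without error. With error probability $1/3$, the bound $O(n)$ is due to \cite{AEG22}.}
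\label{table:bounds}
\end{table}

\section{Technical overview}\label{sec:overview}

Let $\delta$ be the minimum degree of $G$. As in \cite{KT19,GNT20,AEG22}, the plan is to merge the vertices into about $n/\delta$ classes while preserving non-trivial minimum cuts, and then to pack about $\delta$ spanning forests in the resulting multigraph. The new requirement is that the answers to our queries must \emph{prove} that each merge is harmless.

\subsection{Core contraction}

Suppose we have learned a set $H$ of edges. Among the partitions $\Pcal$ of $V$ whose parts all have at least $\delta/10$ vertices, take one that minimizes
\[
(\text{number of edges of $H$ between different parts})-2\delta(|\Pcal|-1)\enspace .
\]
A minimum cut of $G$ cannot divide a part into two pieces of size at least $\delta/10$, since splitting that part would lower the objective. So each part lies on one side of the cut, apart from fewer than $\delta/10$ exceptions. If the cut is non-trivial, then a vertex with two thirds of its neighbors in its own part cannot be an exception. Such vertices belong to the \emph{core} of the part, and we may merge them.

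The step from almost unsplit clusters to unsplit cores is due to Kawarabayashi and Thorup \cite{KT19}; see also \cite{Sar21}. Without the size constraint, the objective is the one in Cunningham's optimal attack problem \cite{Cun85}. What we add is to compute the clusters from the learned edges alone, and to use the minimum value $\Phi$ of the objective as a potential. It always lies in $[-20n,0]$. If we learn new edges $F$ and optimize again, then $\Phi$ rises by at least the number of edges of $F$ that cross the \emph{new} optimal partition.

It therefore suffices to find a small set $F$ such that the new optimal partition either has large cores or is crossed by many edges of $F$. In the first case we halve the number $u$ of unmerged vertices. In the second case we charge the queries to $\Phi$. The difficulty is that the partition depends on $F$, and our two algorithms handle this in different ways.

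\subsection{Deterministic algorithm}

If the cores are small, then many edges of $G$ cross the current partition, and a greedy search finds $\Omega(u)$ of them that are well spread over the vertices. We add these to $F$ and optimize again. The new partition may avoid the new edges, but this can happen only $O(\log n)$ times. We show this with the entropy argument that Khandekar, Khot, Orecchia, and Vishnoi \cite{KKOV07} developed for the cut-matching game. Our matchings consist of single edges of $G$, so no flows have to be computed. Altogether we learn $O(n\log n)$ edges, each by binary search.

\subsection{Zero-error algorithm}

To reach $O(n)$ queries we must learn only $O(n)$ edges and spend $O(1)$ queries on each.

\paragraph{Few edges.} If $F$ is an independent random sample, then it crosses \emph{every} partition with small cores many times. There are too many partitions for a direct union bound. We instead describe a partition by a spanning forest of the sampled edges inside its parts, and take a union bound over these forests. This is a sample compression argument \cite{LW86}, in the spirit of the sampling lemma of Karger, Klein, and Tarjan \cite{KKT95}.

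\paragraph{Cheap edges.} The routine Recover-$k$-From-All of \cite{AEG22} finds edges at constant amortized cost. It groups the rows of the adjacency matrix by degree, samples one set of columns for each group, and learns the resulting sparse submatrix. The edges found in different rows can be strongly correlated, which would break our union bound. We keep this outline, but divide the rows into random batches and sample a column separately for each batch. The batch size depends on the column. It is chosen so that most ones in the column are alone in their batch, and these ones are then sampled exactly independently. Small batches occur only for dense columns, and there are few enough of those that the amortized cost remains constant.

\subsection{Open questions}

\paragraph{Lower bounds.} Is $\Omega(n)$ also a lower bound for algorithms with constant error? Do deterministic algorithms need $\omega(n)$ queries?

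\paragraph{Upper bounds.} Do weighted graphs admit a deterministic or zero-error algorithm with $\tOh(n)$ queries? Our proof that cores are not split uses that $G$ is simple. Also, we find optimal partitions by exhaustive search and make no claim about running time. Can the same query bounds be achieved in polynomial time?

\subsection{Organization}

Section~\ref{sec:prelim} collects notation and the known results that we use. Section~\ref{sec:core} develops core contraction and applies it to prove Theorem~\ref{thm:det}. Section~\ref{sec:sample} gives the sampling routine, and Section~\ref{sec:linear} proves Theorem~\ref{thm:zero}. We have not optimized constants.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation (graphs).} Throughout, $G=(V,E)$ is a simple graph with $n\ge2$ vertices, adjacency matrix $A$, and minimum degree $\delta$. We write $d(v)$ for the degree of $v$, $d_S(v)$ for its number of neighbors in $S$, $\cut(S)$ for the set of edges leaving $S$, and $\chi_S$ for the characteristic vector of $S$. An \emph{arc} is an ordered pair $(v,w)$ with $\{v,w\}\in E$. Both algorithms begin by querying all $n$ degrees, so we treat the degrees as known.

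A cut is \emph{non-trivial} if each side has at least two vertices. Every minimum cut has at most $\delta$ edges. A non-trivial minimum cut contains at most $d(v)/2$ of the edges at any vertex $v$, since otherwise moving $v$ to the other side would give a smaller cut.

\paragraph{Notation (partitions).} An edge or arc \emph{crosses} a partition $\Pcal$ of $V$ if its endpoints are in different parts. For $F\subseteq E$, let $e_F(\Pcal)$ be the number of edges of $F$ that cross $\Pcal$. We say that $\Pcal$ \emph{coarsens} a partition $\Pi$ if each part of $\Pcal$ is a union of classes of $\Pi$. The multigraph $G/\Pi$ is obtained by merging each class of $\Pi$ into one vertex and deleting loops. Classes need not be connected in $G$. We call $\Pi$ \emph{safe} if no non-trivial minimum cut of $G$ separates two vertices of the same class.

\paragraph{Useful bounds.} If $X$ is a sum of independent $\{0,1\}$ random variables with $\bbE[X]\ge\mu$, then the Chernoff bound gives
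\begin{equation}\label{eq:chernoff}
\Pr[X<\mu/2]\le\exp(-\mu/8)\enspace .
\end{equation}
Let $h$ denote Shannon entropy with natural logarithms. Let $\mu,\nu$ be distributions at total variation distance $\tau$, and let $\sigma=(\mu+\nu)/2$. Both are at distance $\tau/2$ from $\sigma$, so Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
2h(\sigma)-h(\mu)-h(\nu)=\mathrm{KL}(\mu\|\sigma)+\mathrm{KL}(\nu\|\sigma)\ge\tau^2\ge2\tau-1\enspace .
\end{equation}

\subsection{Cut query primitives}

A \emph{matrix query} to a Boolean matrix $M$ specifies Boolean vectors $x,y$ and returns $x^TMy$.

\begin{proposition}\label{prop:matrix}
A matrix query to $A$, and hence to any submatrix of $A$, can be answered with four cut queries.
\end{proposition}

\begin{proof}
The number of edges inside a set $S$ is $i(S)=\frac12\big(\sum_{v\in S}d(v)-|\cut(S)|\big)$, which costs one query. For any $X,Y\subseteq V$, comparing the contributions of each edge to the two sides shows that
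\[
\chi_X^TA\chi_Y=i(X\cup Y)+i(X\cap Y)-i(X\setminus Y)-i(Y\setminus X)\enspace .\qedhere
\]
\end{proof}

In particular, $d_S(v)$ costs $O(1)$ queries. The contribution of known edges can be subtracted from any answer. So for a known set $H\subseteq E$ we can test with $O(1)$ queries whether an edge of $E\setminus H$ joins $v$ to $S$, and find such an edge by binary search with $O(\log n)$ queries.

\begin{theorem}[\cite{CK08}, see also \cite{BM11}]\label{thm:CK}
An unknown simple graph with $N$ vertices and a given number $m\ge2$ of edges can be learned deterministically with $O(m\log N/\log m)$ queries, each of which returns the number of edges inside a chosen set of vertices.
\end{theorem}

\begin{corollary}\label{cor:learn}
Let $t\ge2$, and let $M$ be a Boolean matrix with at most $t^2$ rows, at most $t^2$ columns, and an unknown number $m$ of ones. Then $M$ can be learned deterministically with $O(m+\sqrt t)$ matrix queries.
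\end{corollary}

\begin{proof}
One query gives $m$. If $m<t^{1/4}$, find the ones by binary search with $O(m\log t)=O(\sqrt t)$ queries. Otherwise view $M$ as a bipartite graph with at most $2t^2$ vertices. Counting the edges inside a vertex set is one matrix query, so Theorem~\ref{thm:CK} learns $M$ with $O(m\log t/\log m)=O(m)$ queries.
\end{proof}

\subsection{Edge connectivity certificates}

A spanning forest of a graph consists of a spanning tree of each connected component.

\begin{theorem}[\cite{Har08,LC24}]\label{thm:forest}
Given cut query access to a $q$-vertex graph with positive edge weights, a spanning forest can be found deterministically with $O(q\log q)$ queries, and by a zero-error randomized algorithm with $O(q)$ queries in expectation.
\end{theorem}

The deterministic algorithm is Prim's algorithm with binary search. The zero-error algorithm is due to Liao and Chakrabarty \cite{LC24} and extends the one of \cite{AEG22} for simple graphs. We combine these with the forest packing certificate of Nagamochi and Ibaraki \cite{NI92}.

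\begin{corollary}\label{cor:finish}
Given a safe partition $\Pi$ with $q$ classes, we can determine $\lambda(G)$ and all minimum cuts of $G$ deterministically with $O((\delta+1)q\log n)$ cut queries, and with zero error with $O((\delta+1)q)$ cut queries in expectation.
\end{corollary}

\begin{proof}
For $i=1,\ldots,\delta+1$, find a spanning forest $J_i$ of the multigraph $G/\Pi$ with the edges of $J_1,\ldots,J_{i-1}$ removed. Regard multiplicities as weights. A cut query to this multigraph costs one cut query to $G$, so Theorem~\ref{thm:forest} gives the stated costs.

Let $J$ be the union of the forests. If $J$ misses an edge of a cut of $G/\Pi$, then every $J_i$ contains an edge of that cut. Hence $J$ and $G/\Pi$ have the same cuts of value at most $\delta$, with the same values. Since $\Pi$ is safe, these include all non-trivial minimum cuts of $G$. The values of the trivial cuts are the degrees.
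\end{proof}

\section{Core contraction and a direct application}\label{sec:core}

\subsection{Optimal partitions and their cores}

For core contraction we assume $\delta>10$. A set of vertices is \emph{large} if it has at least $\delta/10$ elements.

\begin{definition}[State]
A \emph{state} is a pair $(\Pi,H)$, where $H\subseteq E$ is a known set of edges and $\Pi$ is a safe partition in which every class is either a singleton or large. We write $U$ for the set of vertices in singleton classes and $u=|U|$. The state is \emph{active} if $\delta u>200(n+|H|)$.
\end{definition}

There are at most $10n/\delta$ large classes. An active state therefore satisfies
\begin{equation}\label{eq:active}
|\Pi|\le2u,\qquad 2|H|<\frac{\delta u}{100},\qquad \frac nu<\frac{\delta}{200}\enspace ,
\end{equation}
and a state that is not active satisfies
\begin{equation}\label{eq:inactive}
|\Pi|\le\frac{210(n+|H|)}{\delta}\enspace .
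\end{equation}

\begin{definition}[Optimal partition, potential]
A partition $\Pcal$ of $V$ is \emph{admissible} for $\Pi$ if it coarsens $\Pi$ and all of its parts are large. Let
\[
\val_H(\Pcal)=e_H(\Pcal)-2\delta(|\Pcal|-1)\enspace .
\]
The \emph{potential} $\Phi(\Pi,H)$ is the minimum of $\val_H(\Pcal)$ over admissible $\Pcal$. A partition attaining the minimum is \emph{optimal} for $(\Pi,H)$.
\end{definition}

Finding an optimal partition takes no queries. The partition $\{V\}$ is admissible and has value zero, and an admissible partition has at most $10n/\delta$ parts. Thus
\begin{equation}\label{eq:range}
-20n\le\Phi(\Pi,H)\le0\enspace .
\end{equation}

\begin{definition}[Anchored, loose, core]
Let $\Pcal$ coarsen $\Pi$ and let $C\in\Pcal$. A vertex $v\in U\cap C$ is \emph{anchored} in $\Pcal$ if
\[
d_C(v)\ge\min\{2d(v)/3,\;2\delta\}\enspace ,
\]
and \emph{loose} otherwise. The set $\core(C)$ consists of the anchored vertices in $C$ and all vertices of the large classes contained in $C$.
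\end{definition}

The loose vertices of a given partition can be identified with $O(u)$ cut queries.

\begin{lemma}\label{lem:safe}
Let $\Pcal$ be optimal for a state $(\Pi,H)$ and let $C\in\Pcal$. Then no non-trivial minimum cut of $G$ separates two vertices of $\core(C)$.
\end{lemma}

\begin{proof}
Let $S$ be a side of a non-trivial minimum cut. Since $\Pi$ is safe, $C\cap S$ and $C\setminus S$ are unions of classes. If both were large, then replacing $C$ by these two sets would give an admissible partition. Its value would be at most $\val_H(\Pcal)+|\cut(S)|-2\delta<\val_H(\Pcal)$, a contradiction. After possibly exchanging the two sides, we thus have $|C\cap S|<\delta/10$.

We show that $\core(C)$ is disjoint from $S$. A large class in $C$ lies on one side of the cut and does not fit into $C\cap S$, so it is disjoint from $S$. Now suppose that $v\in C\cap S$ is anchored. As $G$ is simple, fewer than $\delta/10$ edges join $v$ to $C\cap S$. The number of edges at $v$ in $\cut(S)$ is therefore greater than
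\[
\min\{2d(v)/3,\;2\delta\}-\delta/10\ge\min\{d(v)/2,\;\delta\}\enspace .
\]
But a non-trivial minimum cut contains at most $\min\{d(v)/2,\delta\}$ edges at $v$.
\end{proof}

To \emph{contract the cores} of $\Pcal$ means the following: for each $C\in\Pcal$ whose core is large, merge the classes of $\Pi$ inside $\core(C)$ into one class.

\begin{lemma}\label{lem:halve}
Let $\Pcal$ coarsen $\Pi$ and have $\ell$ loose vertices. After contracting the cores of $\Pcal$, at most $2\ell$ singleton classes remain.
\end{lemma}

\begin{proof}
Suppose that an anchored vertex $v$ in a part $C$ remains a singleton. Then $|\core(C)|<\delta/10$, while $|C|\ge d_C(v)\ge2\delta/3$. All vertices of $C\setminus\core(C)$ are loose, so $C$ contains more loose vertices than anchored ones. Summing over such parts, at most $\ell$ anchored vertices remain singletons.
\end{proof}

\subsection{The general technique}

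\begin{technique}[Core contraction]\label{tech:core}
Start with the partition $\Pi$ into singletons and $H=\emptyset$. While $(\Pi,H)$ is active, perform a \emph{round}: learn a set $F\subseteq E\setminus H$, compute an optimal partition $\Pcal$ for $(\Pi,H\cup F)$, and make one of the following moves.
\begin{enumerate}
\item \emph{Contract}: contract the cores of $\Pcal$ and leave $H$ unchanged. This move is allowed only if $\Pcal$ has at most $u/4$ loose vertices.
\item \emph{Commit}: replace $H$ by $H\cup F$. The \emph{gain} of this move is $e_F(\Pcal)$.
\item \emph{Discard}: leave $\Pi$ and $H$ unchanged.
\end{enumerate}
\end{technique}

The next theorem holds no matter how $F$ is chosen. This is why randomness will affect only the cost of our zero-error algorithm.

\begin{theorem}\label{thm:core}
In every run of Technique~\ref{tech:core},
\begin{enumerate}
\item $(\Pi,H)$ is always a state, and in particular $\Pi$ is always safe,
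\item every contract move reduces $u$ to at most half its value, and
\item the gains of all commit moves sum to at most $20n$.
\end{enumerate}
\end{theorem}

\begin{proof}
A contract move creates only large classes, and it keeps $\Pi$ safe by Lemma~\ref{lem:safe} applied to the state $(\Pi,H\cup F)$. This proves item~1. Item~2 follows from Lemma~\ref{lem:halve}.

For item~3, a contract move can only shrink the set of admissible partitions, so it does not decrease $\Phi$. In a commit move $F$ is disjoint from $H$, and therefore
\[
\Phi(\Pi,H\cup F)=\val_H(\Pcal)+e_F(\Pcal)\ge\Phi(\Pi,H)+e_F(\Pcal)\enspace .
\]
The bound now follows from \eqref{eq:range}.
\end{proof}

\subsection{Deterministic edge connectivity with $O(n\log^2 n)$ cut queries}\label{sec:det}

Fix an active state. For $v\in U$, let $\hat d(v)$ be the power of two with $d(v)\le\hat d(v)<2d(v)$. Give each arc $(v,w)$ with $v\in U$ the \emph{weight} $1/\hat d(v)$. Every weight is at most $1/\delta$, and the arcs out of one vertex have total weight at most one. The total weight of the arcs ending in a class $X\in\Pi$ is
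\[
\omega(X)=\sum_{v\in U}\frac{d_X(v)}{\hat d(v)}\enspace .
\]
Since $\hat d$ takes $O(\log n)$ values, $\omega(X)$ can be computed with $O(\log n)$ matrix queries.

We place one \emph{source token} at each singleton class, and $\lceil\omega(X)\rceil$ \emph{target tokens} at each class $X$. By \eqref{eq:active} there are at most $u+u+|\Pi|\le4u$ tokens. Algorithm~\ref{alg:det} repeatedly pairs source tokens with target tokens along edges that cross the current optimal partition.

\begin{algorithm}[ht]
\caption{One deterministic round}\label{alg:det}
\textbf{Input:} Cut query access to $G$ and an active state $(\Pi,H)$.\\
\textbf{Output:} The state after a contract or commit move.
\begin{algorithmic}[1]
\State Compute $\omega(X)$ for all $X\in\Pi$, place the tokens, and set $F\gets\emptyset$.
\Loop
\State Compute an optimal partition $\Pcal$ for $(\Pi,H\cup F)$ and find its loose vertices.
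\If{at most $u/4$ vertices are loose} contract and return.\label{line:contract}
\EndIf
\If{$e_F(\Pcal)\ge u/600$} commit and return.\label{line:commit}
\EndIf
\State Set $L\gets\emptyset$ and declare all target tokens free.
\ForAll{$v\in U$}
\State Let $W$ be the union of the classes that lie outside the part of $v$ and have a free token.
\If{there is an edge $\{v,w\}\in E\setminus(H\cup F\cup L)$ with $w\in W$}
\State Find one such edge and add it to $L$.
\State Pair the source token of $v$ with a free token at the class of $w$, which is then no longer free.
\EndIf
\EndFor
\State $F\gets F\cup L$.\label{line:add}
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:detround}
Suppose that $\delta\ge1600\ln(4n)$. Then Algorithm~\ref{alg:det} returns after $O(u\log^2 n)$ cut queries, and at that point $|F|\le8u\ln(4n)$.
\end{lemma}

\begin{proof}
For the analysis, let each token $a$ carry a probability distribution $\mu_a$ on the set of tokens. Initially $\mu_a$ is the point mass at $a$. Whenever line~\ref{line:add} is executed, for each pair $a,b$ formed in that iteration we replace both $\mu_a$ and $\mu_b$ by their average. The pairs of one iteration are disjoint. Each edge of $F$ corresponds to exactly one averaging, between tokens at the classes of its endpoints. Let $\Psi=\sum_a h(\mu_a)$, so that $0\le\Psi\le4u\ln(4n)$.

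We prove by induction that $|F|\le2\Psi$ at the start of every iteration. This is clear for the first one. Consider an iteration that starts with $|F|\le2\Psi$ and does not return. By the assumption on $\delta$,
\begin{equation}\label{eq:Fsmall}
|F|\le8u\ln(4n)\le\delta u/200\enspace .
\end{equation}

\paragraph{Step 1: many edges are found.} More than a third of the arcs out of a loose vertex cross $\Pcal$, and these have total weight more than $1/6$. As we did not return in line~\ref{line:contract}, the arcs out of $U$ that cross $\Pcal$ have total weight more than $u/24$. At the end of the for loop, each such arc $(v,w)$ is of one of the following kinds, since otherwise $v$ would have been paired at its turn.
\begin{itemize}
\item Its edge lies in $H\cup F$. These arcs weigh at most $2(|H|+|F|)/\delta\le u/50$, by \eqref{eq:active} and \eqref{eq:Fsmall}.
\item Its edge lies in $L$. These arcs weigh at most $2|L|/\delta\le|L|$.
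\item The source token of $v$ is paired. These arcs weigh at most $|L|$.
\item The class $X$ of $w$ has no free token. All $\lceil\omega(X)\rceil$ target tokens of such a class are paired, so these arcs also weigh at most $|L|$.
\end{itemize}
Hence $3|L|\ge u/24-u/50$, which gives $|L|\ge u/150$.

\paragraph{Step 2: the distributions nearly respect $\Pcal$.} Keep the current partition $\Pcal$ fixed. Each token lies in the part that contains its class. Let $\ell_a$ be the mass that $\mu_a$ puts on tokens outside the part of $a$. We follow $\sum_a\ell_a$ through all averagings made in earlier iterations. It starts at zero. Averaging two tokens of the same part does not change it. Averaging two tokens of different parts raises each of their two terms by at most $1/2$. The latter happens once for each edge of $F$ that crosses $\Pcal$. As we did not return in line~\ref{line:commit},
\[
\sum_a\ell_a\le e_F(\Pcal)<u/600\le|L|/4\enspace .
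\]

\paragraph{Step 3: the entropy grows.} Two tokens $a,b$ paired in this iteration lie in different parts. Comparing the masses that $\mu_a$ and $\mu_b$ put on the part of $a$ shows that their total variation distance is at least $1-\ell_a-\ell_b$. By \eqref{eq:pinsker}, averaging them raises $\Psi$ by at least $1-2\ell_a-2\ell_b$. The pairs are disjoint, so $\Psi$ rises by at least
\[
|L|-2\sum_a\ell_a\ge|L|/2\enspace .
\]
This completes the induction.

\paragraph{Total number of queries.} We have shown that $|F|\le8u\ln(4n)$ throughout. By Step~1 there are therefore $O(\log n)$ iterations. Each costs $O(u\log n)$ queries, as does the computation of all the values $\omega(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
If $\delta<1600\ln(4n)$, apply Corollary~\ref{cor:finish} to the partition into singletons. This takes $O(n\log^2 n)$ queries.

Otherwise run Technique~\ref{tech:core} with Algorithm~\ref{alg:det} as the round. By item~2 of Theorem~\ref{thm:core}, the values of $u$ at the start of the rounds that contract sum to at most $2n$. A round that commits has gain at least $u/600$, so by item~3 the values of $u$ in these rounds sum to at most $12000n$. By Lemma~\ref{lem:detround}, all rounds together make $O(n\log^2 n)$ queries, and at the end $|H|=O(n\log n)$.

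The final partition is safe, and by \eqref{eq:inactive} it has $O(n\log(n)/\delta)$ classes. Corollary~\ref{cor:finish} finishes with $O(n\log^2 n)$ further queries.
\end{proof}

\section{Sampling independent edges with $O(1)$ cut queries each}\label{sec:sample}

In this section we show how to sample the ones of a Boolean matrix independently, after giving up a small random fraction of them. Fix the constant $\eta=1/12000$. A \emph{one} of $M$ is a position $(i,j)$ with $M(i,j)=1$.

\begin{algorithm}[ht]
\caption{SampleOnes$[M](p,K)$}\label{alg:sample}
\textbf{Input:} Matrix query access to $M\in\{0,1\}^{r\times c}$, a probability $p$, and an integer $K\ge2$.\\
\textbf{Output:} A set $Y$ of ones of $M$.
\begin{algorithmic}[1]
\State Divide the columns into $\lceil c/K\rceil$ groups of size at most $K$, and count the ones in each group.\label{line:groups}
\State Let $D(j)$ be the count for the group of column $j$. Ignore the columns with $D(j)=0$.
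\State Let $b(j)$ be the largest $b\in\{1,2,4,\ldots\}$ with $(b-1)D(j)\le\eta r$.
\State Put the rows in a uniformly random order and set $Y\gets\emptyset$.
\ForAll{values $b$ taken by $b(\cdot)$}
\State Cut the row order into consecutive batches of $b$ rows, the last possibly shorter.
\ForAll{batches $I$}
\State Select each column $j$ with $b(j)=b$ with probability $p$, using fresh independent coins.
\State Cut the selected columns into chunks of $K^2b$ columns, the last possibly shorter.
\State For each chunk $J$, learn $M(I,J)$ by Corollary~\ref{cor:learn} with $t=Kb$.\label{line:learn}
\State For each selected column with exactly one $1$ in the rows $I$, add that position to $Y$.
\EndFor
\EndFor
\State Return $Y$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:sample}
Let $M\in\{0,1\}^{r\times c}$ have $m$ ones, where $r\ge1$. Algorithm~\ref{alg:sample} makes $O(pm+Kr+c/K)$ matrix queries in expectation. Moreover, there is a random set $Z$ of ones of $M$ such that
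\begin{enumerate}
\item $\bbE[|Z|]\ge(1-\eta)m$, and
\item conditioned on $Z$, the output $Y$ is a subset of $Z$ that contains each element independently with probability $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a one $(i,j)$ \emph{isolated} if, when the rows are cut into batches of size $b(j)$, the batch of row $i$ contains no other one of column $j$. Let $Z$ be the set of isolated ones. It is determined by the order of the rows.

\paragraph{Item 1.} Fix a one $(i,j)$. If $b(j)=1$, it is isolated. Otherwise $1\le D(j)\le\eta r$, and in particular $r\ge2$. Column $j$ has at most $D(j)-1$ other ones, and any given other row shares a batch with row $i$ with probability at most $(b(j)-1)/(r-1)$. So $(i,j)$ fails to be isolated with probability at most
\[
(b(j)-1)\,\frac{D(j)-1}{r-1}\le(b(j)-1)\,\frac{D(j)}{r}\le\eta\enspace .
\]

\paragraph{Item 2.} Fix the order of the rows. A one $(i,j)$ is put into $Y$ exactly when it is isolated and column $j$ is selected for the batch of row $i$. Distinct isolated ones belong to distinct pairs of a batch and a column, so they are decided by distinct coins.

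\paragraph{Number of queries.} Line~\ref{line:groups} makes at most $c/K+1$ queries. In line~\ref{line:learn}, a chunk costs $O(1)$ queries for each one that is learned, plus an overhead of $O(\sqrt{Kb})$. Each one of $M$ is learned at most once, and this happens with probability $p$. So the first kind of cost totals $O(pm)$ in expectation.

To bound the overhead, fix a value $b$ that occurs, and let $c_b$ be the number of columns with $b(j)=b$. Since $b\le\eta r+1\le2r$, there are at most $r/b+1\le3r/b$ batches. By the maximality of $b(j)$, each of the $c_b$ columns has $D(j)>\eta r/(2b)$. As $\sum_jD(j)\le Km$, we get $c_b\le2bKm/(\eta r)$. The expected number of chunks for one batch is thus at most
\[
1+\frac{pc_b}{K^2b}\le1+\frac{2pm}{\eta rK}\enspace .
\]
Summing over the powers of two, the expected overhead is at most a constant times
\[
\sum_b\frac{3r}{b}\left(1+\frac{2pm}{\eta rK}\right)\sqrt{Kb}
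=3\left(r\sqrt K+\frac{2pm}{\eta\sqrt K}\right)\sum_b\frac1{\sqrt b}
=O(Kr+pm)\enspace .\qedhere
\]
\end{proof}

\section{Zero-error edge connectivity with $O(n)$ cut queries}\label{sec:linear}

Assume for now that $\delta\ge10^6$, and fix an active state $(\Pi,H)$. Set
\[
K=\left\lceil10^4\sqrt{n/u}\,\right\rceil\qquad\text{and}\qquad p=K/\delta\enspace .
\]
Then $K\ge10^4$ and $n/K\le Ku$. By \eqref{eq:active} we also have $K\le708\sqrt\delta+1\le\delta$, so $p\le1$.

A round will sample $O(K)$ arcs in expectation out of each vertex of $U$. To use the same probability $p$ everywhere, we first thin out the neighborhoods of the vertices of high degree. The \emph{level} $a(v)$ of $v\in U$ is $0$ if $d(v)<12\delta$, and otherwise it is the integer $a\ge1$ with $6\delta\le2^{-a}d(v)<12\delta$. Let $U_a$ be the set of vertices of level $a$. The round is given in Algorithm~\ref{alg:rand}.

\begin{algorithm}[ht]
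\caption{One randomized round}\label{alg:rand}
\textbf{Input:} Cut query access to $G$ and an active state $(\Pi,H)$.\\
\textbf{Output:} The state after a contract, commit, or discard move.
\begin{algorithmic}[1]
\ForAll{levels $a$ with $U_a\ne\emptyset$, independently}
\State Form $Q_a$ by including each vertex of $V$ independently with probability $2^{-a}$.
\State $Y_a\gets$ SampleOnes$[A(U_a,Q_a)](p,K)$. \Comment{$Y_a$ is a set of arcs}
\EndFor
\State Let $Y=\bigcup_aY_a$ and $F=\{\{v,w\}:(v,w)\in Y\}\setminus H$.
\State Compute an optimal partition $\Pcal$ for $(\Pi,H\cup F)$ and find its loose vertices.
\If{at most $u/4$ vertices are loose} contract.
\ElsIf{$|F|\le120Ku$ and $e_F(\Pcal)\ge Ku/80$} commit.
\Else{} discard.
\EndIf
\end{algorithmic}
\end{algorithm}

\subsection{Preparatory lemmas}

Let $B$ be the set of arcs $(v,w)$ with $v\in U$ and $w\in Q_{a(v)}$. These are the ones of the matrices passed to SampleOnes. By the choice of the levels,
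\begin{equation}\label{eq:B}
\bbE[|B|]\le12\delta u\enspace .
\end{equation}

\begin{lemma}\label{lem:cost}
Algorithm~\ref{alg:rand} makes $O(Ku)$ cut queries in expectation.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:matrix} and Lemma~\ref{lem:sample}, the expected cost of the calls to SampleOnes is at most a constant times
\[
p\,\bbE[|B|]+K\sum_a|U_a|+\frac1K\sum_a\bbE[|Q_a|]\le12Ku+Ku+\frac{2n}{K}\le15Ku\enspace .
\]
Finding the loose vertices takes $O(u)$ queries.
\end{proof}

The next lemma holds for all partitions at once, so it applies to the optimal partition even though that partition depends on $F$.

\begin{lemma}\label{lem:hit}
With probability at least $1/2$, the set $F$ in Algorithm~\ref{alg:rand} has both of the following properties.
\begin{enumerate}
\item $|F|\le120Ku$.
\item Every partition $\Pcal$ that coarsens $\Pi$ and has more than $u/4$ loose vertices satisfies $e_F(\Pcal)\ge Ku/80$.
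\end{enumerate}
In particular, the round contracts or commits with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $Z\subseteq B$ be the union over all levels of the sets given by Lemma~\ref{lem:sample}. Conditioned on the sets $Q_a$ and on $Z$, the set $Y$ contains each arc of $Z$ independently with probability $p$, and no other arcs. Call $v\in U$ \emph{thin} if $a(v)\ge1$ and fewer than $3\delta$ arcs of $B$ start at $v$. By \eqref{eq:chernoff}, a given vertex is thin with probability at most $\exp(-3\delta/4)\le1/1000$.

Consider the four conditions
\begin{enumerate}
\item[(a)] $|B|\le120\delta u$,
\item[(b)] $|B\setminus Z|\le\delta u/100$,
\item[(c)] at most $u/100$ vertices are thin,
\item[(d)] $|Y|\le120Ku$.
\end{enumerate}
By \eqref{eq:B} and Lemma~\ref{lem:sample}, the four quantities have expectations at most $12\delta u$, $12\eta\delta u=\delta u/1000$, $u/1000$, and $12Ku$. By Markov's inequality each condition fails with probability at most $1/10$. Condition~(d) implies item~1. It remains to show that, for any fixed choice of the $Q_a$ and of $Z$ satisfying (a)--(c), item~2 fails with probability at most $1/10$ over the choice of $Y$.

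Fix such a choice. Let $Z'$ consist of the arcs of $Z$ whose edges are not in $H$, and let $Y'=Y\cap Z'$. The edges underlying $Y'$ are exactly the edges of $F$.

\paragraph{Step 1: many arcs of $Z'$ cross each partition in item~2.} Let $\Pcal$ be as in item~2, and let $v$ be loose and not thin. If $a(v)=0$, then all arcs out of $v$ are in $B$, and more than $d(v)/3\ge\delta/3$ of them cross $\Pcal$. If $a(v)\ge1$, then at least $3\delta$ arcs out of $v$ are in $B$. Since $v$ has fewer than $2\delta$ neighbors in its own part, more than $\delta$ of these cross $\Pcal$. By (b), (c), and \eqref{eq:active}, the number of arcs of $Z'$ that cross $\Pcal$ is at least
\[
\left(\frac u4-\frac u{100}\right)\frac\delta3-|B\setminus Z|-2|H|\ge\frac{8\delta u}{100}-\frac{2\delta u}{100}\ge\frac{\delta u}{20}\enspace .
\]

\paragraph{Step 2: a union bound over small sets of arcs.} For $T\subseteq Z'$, let $\Pcal_T$ be the finest partition that coarsens $\Pi$ and is crossed by no arc of $T$. Call $T$ a \emph{candidate} if $|T|\le2u$ and at least $\delta u/20$ arcs of $Z'$ cross $\Pcal_T$. The collection of candidates does not depend on $Y$. Call a candidate $T$ \emph{bad} if $T\subseteq Y'$ and fewer than $Ku/40$ arcs of $Y'$ cross $\Pcal_T$.

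No arc of $T$ crosses $\Pcal_T$, so the two events in the last definition are independent. The first has probability $p^{|T|}$. The expected number of arcs of $Y'$ that cross $\Pcal_T$ is at least $Ku/20$, so by \eqref{eq:chernoff} the second has probability at most $\exp(-Ku/160)$. By (a) we have $p|Z'|\le120Ku$, and hence
\[
\sum_{k=0}^{2u}\binom{|Z'|}{k}p^k\le\sum_{k=0}^{2u}\frac{(120Ku)^k}{k!}\le(60K)^{2u}\sum_{k=0}^{2u}\frac{(2u)^k}{k!}\le(60\mathrm{e}K)^{2u}\enspace .
\]
The probability that some candidate is bad is therefore at most
\[
\exp\Big(u\big(2\ln(60\mathrm{e}K)-K/160\big)\Big)\le\exp(-30u)\le\frac1{10}\enspace ,
\]
where we used $K\ge10^4$.

\paragraph{Step 3: from candidates to all partitions.} Suppose that no candidate is bad, and let $\Pcal$ be as in item~2. The arcs of $Y'$ that do not cross $\Pcal$ form a multigraph on the classes of $\Pi$. Ignoring directions, let $T$ be a spanning forest of this multigraph. Then $|T|<|\Pi|\le2u$, and $\Pcal$ coarsens $\Pcal_T$. Every arc that crosses $\Pcal$ thus crosses $\Pcal_T$, and by Step~1 the set $T$ is a candidate.

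Since $T\subseteq Y'$ and $T$ is not bad, at least $Ku/40$ arcs of $Y'$ cross $\Pcal_T$. All of these arcs cross $\Pcal$. Indeed, if an arc of $Y'$ does not cross $\Pcal$, then the classes of its endpoints are connected in $T$, and so it does not cross $\Pcal_T$. An edge gives rise to at most two arcs, so $e_F(\Pcal)\ge Ku/80$.
\end{proof}

\subsection{Algorithm and correctness}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
If $\delta<10^6$, apply the zero-error version of Corollary~\ref{cor:finish} to the partition into singletons. This takes $O(n)$ queries in expectation. Otherwise run Technique~\ref{tech:core} with Algorithm~\ref{alg:rand} as the round, and then apply the same corollary to the final partition. By Theorem~\ref{thm:core} this partition is safe for every outcome of the random choices, so the output is always correct.

It remains to count queries. Let $N_t$ be the value of $Ku$ at the start of round $t$, and let $I_t$ indicate that round $t$ contracts or commits. Set $N_t=I_t=0$ if there is no round $t$. We first show that in every run
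\begin{equation}\label{eq:sum}
\sum_tN_tI_t=O(n)\enspace .
\end{equation}
We have $Ku\le2\cdot10^4\sqrt{nu}$, and after $i$ contract moves $u\le n/2^i$. The rounds that contract thus contribute at most $2\cdot10^4\,n\sum_{i\ge0}2^{-i/2}=O(n)$. A round that commits has gain at least $N_t/80$, so by item~3 of Theorem~\ref{thm:core} these rounds contribute at most $1600n$. This proves \eqref{eq:sum}. A commit adds at most $120N_t$ edges to $H$, so we also have $|H|\le192000n$ at all times.

The value $N_t$ is determined by the history before round $t$. Conditioned on this history, the round has $I_t=1$ with probability at least $1/2$ if it takes place, by Lemma~\ref{lem:hit}. Therefore
\[
\sum_t\bbE[N_t]\le2\sum_t\bbE[N_tI_t]=O(n)\enspace .
\]
In particular the rounds end with probability one, and by Lemma~\ref{lem:cost} they make $O(n)$ queries in expectation.

Finally, \eqref{eq:inactive} and the bound on $|H|$ show that the final partition has $O(n/\delta)$ classes. The application of Corollary~\ref{cor:finish} therefore also makes $O(n)$ queries in expectation.
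\end{proof}

\begin{thebibliography}{KKOV07}
\small

\bibitem[AEG+22]{AEG22}
S.~Apers, Y.~Efron, P.~Gawrychowski, T.~Lee, S.~Mukhopadhyay, and D.~Nanongkai.
Cut query algorithms with star contraction.
In \emph{FOCS}, 2022. arXiv:2201.05674.

\bibitem[ASW25]{ASW25}
A.~Anand, T.~Saranurak, and Y.~Wang.
Deterministic edge connectivity and max flow using subquadratic cut queries.
In \emph{SODA}, 2025. arXiv:2410.18704.

\bibitem[BM11]{BM11}
N.~H. Bshouty and H.~Mazzawi.
Reconstructing weighted graphs with minimal query complexity.
\emph{Theoretical Computer Science}, 412(19):1782--1790, 2011.

\bibitem[CK08]{CK08}
S.-S. Choi and J.~H. Kim.
Optimal query complexity bounds for finding graphs.
In \emph{STOC}, pages 749--758, 2008.

\bibitem[Cun85]{Cun85}
W.~H. Cunningham.
Optimal attack and reinforcement of a network.
\emph{Journal of the ACM}, 32(3), 1985.

\bibitem[GK00]{GK00}
V.~Grebinski and G.~Kucherov.
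Optimal reconstruction of graphs under the additive model.
\emph{Algorithmica}, 28(1), 2000.

\bibitem[GNT20]{GNT20}
M.~Ghaffari, K.~Nowicki, and M.~Thorup.
Faster algorithms for edge connectivity via random 2-out contractions.
In \emph{SODA}, 2020.

\bibitem[Har08]{Har08}
N.~J.~A. Harvey.
\emph{Matchings, matroids and submodular functions}.
PhD thesis, MIT, 2008.

\bibitem[HMT88]{HMT88}
A.~Hajnal, W.~Maass, and G.~Tur\'an.
On the communication complexity of graph properties.
In \emph{STOC}, pages 186--191, 1988.

\bibitem[Ken26]{Ken26}
Y.~Kenneth-Mordoch.
Deterministic global minimum cut using $\tilde O(n^{3/2})$ cut queries.
arXiv:2610.23461, 2026.

\bibitem[KKOV07]{KKOV07}
R.~Khandekar, S.~Khot, L.~Orecchia, and N.~K. Vishnoi.
On a cut-matching game for the sparsest cut problem.
Technical Report UCB/EECS-2007-177, University of California, Berkeley, 2007.

\bibitem[KKT95]{KKT95}
D.~R. Karger, P.~N. Klein, and R.~E. Tarjan.
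A randomized linear-time algorithm to find minimum spanning trees.
\emph{Journal of the ACM}, 42(2), 1995.

\bibitem[KT19]{KT19}
K.~Kawarabayashi and M.~Thorup.
Deterministic edge connectivity in near-linear time.
\emph{Journal of the ACM}, 66(1), 2019.

\bibitem[LC24]{LC24}
H.~Liao and D.~Chakrabarty.
Learning spanning forests optimally in weighted undirected graphs with CUT queries.
In \emph{ALT}, 2024. arXiv:2306.10182.

\bibitem[Lee26]{Lee26}
T.~Lee.
Finding and certifying weighted minimum cuts with cut queries.
arXiv:2611.03107, 2026.

\bibitem[LW86]{LW86}
N.~Littlestone and M.~K. Warmuth.
Relating data compression and learnability.
Manuscript, 1986.

\bibitem[MN20]{MN20}
S.~Mukhopadhyay and D.~Nanongkai.
Weighted min-cut: sequential, cut-query, and streaming algorithms.
In \emph{STOC}, 2020.

\bibitem[NI92]{NI92}
H.~Nagamochi and T.~Ibaraki.
A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph.
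\emph{Algorithmica}, 7, 1992.

\bibitem[RSW18]{RSW18}
A.~Rubinstein, T.~Schramm, and S.~M. Weinberg.
Computing exact minimum cuts without knowing the graph.
In \emph{ITCS}, 2018.

\bibitem[Sar21]{Sar21}
T.~Saranurak.
A simple deterministic algorithm for edge connectivity.
In \emph{SOSA}, 2021.

\bibitem[Zha26]{Zha26}
Z.~Zhang.
Settling nondeterministic communication complexity of graph connectivity.
arXiv:2610.32346, 2026.

\end{thebibliography}

\end{document}
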